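\documentclass[12pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2cm]{geometry}
\usepackage[hidelinks]{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\Ps}{\mathcal{P}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\Per}{\operatorname{Per}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\dive}{\operatorname{div}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\sign}{\operatorname{sign}}
\newcommand{\id}{\operatorname{id}}
\renewcommand{\epsilon}{\varepsilon}
\renewcommand{\theenumi}{\roman{enumi}}
\renewcommand{\labelenumi}{(\theenumi)}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
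\theoremstyle{remark}
\newtheorem{rem}[theorem]{Remark}
\numberwithin{equation}{section}

\title{On Taylor's theorem for non-local almost minimal partitions\\
and an application to fractional isoperimetric clusters}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove the fractional counterpart of Taylor's theorem on soap bubbles, for all orders~$s$ close to~$1$. The interfaces of a non-local almost minimal partition of~$\R^3$ meet only in threes along curves, at~$120$ degrees, and in sixes at isolated points, like the cone over the edges of a regular tetrahedron.

The estimates hold up to the singular set and are uniform in~$s$. They yield the list of all entire minimizers in~$\R^3$, and show that fractional minimizers are diffeomorphic to their classical limit.

In higher dimension, fractional isoperimetric clusters have the same structure outside a closed set of codimension four.
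\end{abstract}

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction and main results}

In this paper we determine the singularities of the partitions of~$\R^3$ which minimize, up to a volume error, the sum of the $s$-perimeters of their chambers, when~$s$ is close to~$1$. We then apply the result to the fractional isoperimetric problem with several volume constraints.
\medskip

Plateau observed that the films of a soap froth join in only two ways. Three films may meet along a curve at equal angles, and four such curves may meet at a point at equal angles. Taylor~\cite{Tay76} proved these laws for the clusters of least area constructed by Almgren~\cite{Alm76}. In higher dimension, the regularity near the two kinds of junction is due to Simon~\cite{Sim93} and to Colombo, Edelen and Spolaor~\cite{CES22}.

For the fractional perimeter of~\cite{CRS10}, the study of clusters was started by Colombo and Maggi~\cite{CM17}. They proved existence, and regularity of the interfaces outside a singular set of codimension two, and they asked for a description of the singularities. Cesaroni and Novaga~\cite{CN20} showed that, in the plane and for~$s$ close to~$1$, the only singular minimal cone consists of three equal sectors. They also proved that minimizers converge to classical ones as~$s\to1$, and left open whether they are eventually diffeomorphic to the limit, for lack of a regularity theory up to the singular set. More general interaction coefficients are considered by Gabard and Millot~\cite{GM25}. These works do not describe the minimal cones in~$\R^3$, or the points at which four chambers meet.
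\medskip

Our starting point is the work of Dipierro, Valdinoci and Villa~\cite{DVV24} on almost minimal sets (see also~\cite{CG10} and, for more general error terms, \cite{DSVV26}). They show that a volume error in the minimality inequality gives Euler-Lagrange inequalities in the viscosity sense, with the same constant, and that a modification of the set away from the reference domain is itself a volume error. For a partition, this applies to the chambers which do not touch a given interface. Since nothing is lost in the constant, the resulting inequalities can be linearized near a junction, uniformly in~$s$.

To state the results, let~$n\ge2$, $N\ge2$ and~$s\in(0,1)$. We use the notation
$$\LL(A,B):=\int_A\int_B\frac{dx\,dz}{|x-z|^{n+s}},\qquad
\Per_s(E,\Omega):=\LL(E\cap\Omega,E^c)+\LL(E\setminus\Omega,E^c\cap\Omega).$$
A partition is a family~$\E=(E_1,\dots,E_N)$ of measurable sets, called chambers, such that almost every point of~$\R^n$ belongs to exactly one of them. We set
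$$\Ps_s(\E,\Omega):=\frac{1-s}{2}\sum_{i=1}^N\Per_s(E_i,\Omega),\qquad
|\E\Delta\F|:=\frac12\sum_{i=1}^N|E_i\Delta F_i|.$$

\begin{definition}[Almost minimal partitions]
Let~$\Lambda\ge0$. A partition~$\E$ is $\Lambda$-minimal in an open set~$\Omega$ if
$$\Ps_s(\E,B)\le\Ps_s(\F,B)+\Lambda|\E\Delta\F|$$
for all balls~$B\Subset\Omega$ and all partitions~$\F$ which agree with~$\E$ outside~$B$. It is almost minimal if this holds for some~$\Lambda$.
\end{definition}

The rescaled partition~$(\E-x)/r$ is $\Lambda r^s$-minimal, so for local questions one may take~$\Lambda=1$. Inside~$\Omega$ we identify each chamber with the support of its characteristic function, which changes it by a null set (see Lemma~\ref{lem:density}). Thus the chambers are relatively closed and cover~$\Omega$. The interfaces are the sets~$M_{ij}:=E_i\cap E_j$, for~$i\ne j$.

The configurations allowed by Plateau's laws can be described all at once.

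\begin{definition}[Models]
Let~$0\le m\le\min\{3,n\}$ and let~$I\subseteq\{1,\dots,N\}$ have~$m+1$ elements. A model of order~$m$ is a family~$a=(a_i)_{i\in I}$ of affine functions such that the differences~$a_{ij}:=a_i-a_j$ satisfy
$$|\nabla a_{ij}|=1\qquad\text{for all }i\ne j.$$
Its cells are~$A_i:=\{a_i=\max_l a_l\}$, its faces are~$F_{ij}:=A_i\cap A_j$, and its spine is the $(n-m)$-plane~$\bigcap_iA_i$. The partition into the cells is also called a model.
\end{definition}

The gradients~$\nabla a_i$ are the vertices of a regular simplex. Hence the faces form a hyperplane if~$m=1$, and three half-hyperplanes at~$120$ degrees if~$m=2$. If~$m=3$, they form the product of~$\R^{n-3}$ and the cone over the edges of a regular tetrahedron.

\begin{definition}[Plateau's laws]\label{def:chart}
A Plateau chart for~$\E$ in an open set~$U$ consists of a model~$a$ and a $C^{1,1/2}$-diffeomorphism~$\Phi$ of~$\R^n$ such that
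$$E_i\cap U=\Phi^{-1}(A_i)\cap U\quad\text{for all }i\in I,
\qquad |\nabla(a_{ij}\circ\Phi)|=1\quad\text{on }M_{ij}\cap U.$$
If such a chart exists, we say that~$\E$ obeys Plateau's laws in~$U$.
\end{definition}

The condition on the gradients says that the blow-up of~$\E$ at each point of~$U$ is again a model. So the angles at the junctions are exactly the classical ones.

\subsection{Plateau's laws in dimension three}

Our main result is the following. It has no flatness assumption.

\begin{theorem}\label{th:main}
Let~$n\le3$. There exist~$s_0\in(0,1)$, $r_0>0$ and~$C>0$, depending only on~$N$, with the following property.

If~$s\in[s_0,1)$ and~$\E$ is $1$-minimal in~$B_1$, then~$\E$ obeys Plateau's laws in~$B_{r_0}$, with a chart satisfying
\begin{equation}\label{eq:bounds}
\|\Phi-\id\|_{C^{1,1/2}(\R^n)}\le C\qquad\text{and}\qquad|D\Phi-\mathrm{Id}|\le\tfrac12.
\end{equation}
\end{theorem}

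From this we obtain all the entire minimizers, and in particular all the minimal cones.

\begin{theorem}\label{th:entire}
There exists~$s_0\in(0,1)$, depending only on~$N$, such that, for~$s\in[s_0,1)$, a partition is $0$-minimal in~$\R^3$ if and only if it is a model.
\end{theorem}

The proof of Theorem~\ref{th:main} has four steps:
\begin{enumerate}
\item we obtain Euler-Lagrange inequalities on each interface, and estimate the long-range interactions through the symmetries of the models (Section~\ref{sec:EL});
\item we blow up where a weighted distance from the models is almost maximal, and find harmonic functions on the faces (Proposition~\ref{prop:lin});
\item we derive a balancing condition on the edges, and conclude by a Liouville theorem that partitions which are flat at all scales are regular (Theorem~\ref{th:decay});
\item we deduce flatness at all scales from the classical theory (Proposition~\ref{prop:reif}).
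\end{enumerate}

\begin{rem}
The number~$s_0$ comes from a compactness argument and is not explicit. We do not know whether Theorems~\ref{th:main} and~\ref{th:entire} hold in~$\R^3$ for every~$s\in(0,1)$.
\end{rem}

\begin{rem}
The use of the limit~$s\to1$ to prove regularity is due, for sets, to Caffarelli and Valdinoci~\cite{CV13}. Blowing up where a norm is almost attained is the method of~\cite{Sim97}, used for non-local equations in~\cite{Ser15}. The reflection of sums and differences across an edge, and the kind of vector field used to balance it, come from the classical theory~\cite{Sim93,CES22}.

The reduction from a partition to a single almost minimal set already appears in~\cite{CM17,CN20}. Their regularity statements rely on~\cite{CG10}, in which a gap is reported in~\cite[Remark~1.5]{DVV24}. We do not use those statements.
\end{rem}

\subsection{Convergence to classical clusters}

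Since~\eqref{eq:bounds} is uniform in~$s$, junctions can neither split nor merge in the limit. This answers the question of~\cite{CN20} in the interior of the domain. For the classical perimeter, see~\cite{LM17}.

\begin{theorem}\label{th:conv}
Let~$n\le3$ and~$s_k\to1$. Let~$\E^k$ be $\Lambda$-minimal in~$\Omega$ for~$\Ps_{s_k}$, and suppose that~$\E^k\to\E$ in~$L^1_{\rm loc}(\Omega)$. Let~$\Omega'\Subset\Omega$.

Then, for~$k$ large, there are $C^{1,1/2}$-diffeomorphisms~$\Psi_k$ of~$\R^n$ such that~$\|\Psi_k-\id\|_{C^1(\R^n)}\to0$ and
$$\Psi_k(E_i\cap\Omega')=E_i^k\cap\Psi_k(\Omega')\qquad\text{for all }i.$$
\end{theorem}

Theorems~\ref{th:entire} and~\ref{th:conv} are proved in Section~\ref{sec:conv}.

\subsection{Higher dimensions and fractional isoperimetric clusters}

For~$n\ge4$ there are other classical minimal cones, and we need a flatness assumption. We say that~$\E$ is \emph{$\sigma$-close} to a model~$a$ in~$U$ if
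\begin{equation}\label{eq:close}
x\in E_i\cap U\quad\Longrightarrow\quad i\in I\ \text{ and }\ a_i(x)\ge\max_la_l(x)-\sigma.
\end{equation}

\begin{theorem}\label{th:eps}
Let~$n\ge4$. There exist~$s_0\in(0,1)$ and~$\epsilon_0,r_0,C>0$, depending only on~$n$ and~$N$, with the following property.

If~$s\in[s_0,1)$, and~$\E$ is $1$-minimal and $\epsilon_0$-close to a model in~$B_1$, then~$\E$ obeys Plateau's laws in~$B_{r_0}$, with a chart satisfying~\eqref{eq:bounds}.
\end{theorem}

A fractional isoperimetric cluster is a minimizer of~$\Ps_s(\cdot,\R^n)$ among the partitions whose first~$N-1$ chambers have given finite positive volumes.

\begin{theorem}\label{th:clusters}
There exists~$s_0\in(0,1)$, depending only on~$n$ and~$N$, such that the following holds for~$s\in[s_0,1)$.

Every fractional isoperimetric cluster in~$\R^n$ obeys Plateau's laws in a neighborhood of each point outside a closed set~$\Sigma$. This set is empty if~$n\le3$, and has Hausdorff dimension at most~$n-4$ if~$n\ge4$.
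\end{theorem}

Notice that~$s_0$ does not depend on the volumes. The proof is in Section~\ref{sec:clusters}.

\section{Flatness and Euler-Lagrange inequalities}\label{sec:EL}

\subsection{Preliminary facts}

From now on~$s\in[3/4,1)$. Unless otherwise stated, constants depend only on~$n$ and~$N$. We set~$K(h):=(1-s)|h|^{-n-s}$, and we write~$u(x)=i$ for almost every~$x\in E_i$. Then
$$\Ps_s(\E,B)=\frac12\iint_{\R^{2n}\setminus(B^c\times B^c)}\one_{\{u(x)\ne u(z)\}}\,K(x-z)\,dx\,dz.$$
By a \emph{classical minimizer} we mean a partition which minimizes~$P(\E,B):=\frac12\sum_i\Per(E_i,B)$ under compactly supported changes, in every ball~$B$. The next two results adapt known arguments, and are proved in Appendix~\ref{app:A}.

\begin{lemma}[Uniform density estimates]\label{lem:density}
Let~$\E$ be $\Lambda$-minimal in~$B_r(x)$, with~$\Lambda r^s\le1$. If~$x$ is in the support of~$\chi_{E_i}$, then~$|E_i\cap B_r(x)|\ge cr^n$.
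\end{lemma}

In particular, along a sequence of $1$-minimal partitions, $L^1_{\rm loc}$-convergence implies local Hausdorff convergence of each chamber. A chamber with empty limit eventually leaves every compact set.

\begin{prop}\label{prop:limit}
Let~$\E^k$ be $\Lambda_k$-minimal in~$B_{R_k}$ for~$\Ps_{s_k}$, with~$s_k\to1$, $\Lambda_k\to0$ and~$R_k\to+\infty$. Then a subsequence converges in~$L^1_{\rm loc}(\R^n)$ to a classical minimizer.
\end{prop}

\subsection{Closeness to the models}

The flatness of~$\E$ in~$B_r(x)$ is
$$\beta(x,r):=\inf\big\{\sigma/r\ :\ \E\text{ is $\sigma$-close to some model in }B_r(x)\big\}\in[0,+\infty].$$
Here the order and the position of the model are free.

Only the differences~$a_{ij}$ matter, and a nonempty subfamily of a model is a model. This gives a simple compactness property. Given models~$a^k$, along a subsequence the index set is constant and each number~$\max_la^k_l(0)-a^k_i(0)$ has a limit in~$[0,+\infty]$. After discarding the indices with infinite limit, a further subsequence converges to a model. For large~$k$, the discarded indices play no role in~\eqref{eq:close}, as long as~$U$ and~$\sigma$ stay bounded. In particular, $\beta(x,r)$ is lower semicontinuous under local Hausdorff convergence of the chambers.

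\begin{lemma}\label{lem:find}
Let~$\E$ be $\frac r{40}$-close to~$a$ in~$B_r(x)$, and let~$i\ne j$ in~$I$ satisfy
$$\min\{a_i(x),a_j(x)\}\ge\max_la_l(x)-\frac r{40}.$$
Then there exists~$z\in M_{ij}$ such that~$B_{r/16}(z)$ is contained in~$B_r(x)$ and meets only~$E_i$ and~$E_j$.
\end{lemma}

\begin{proof}
We normalize~$\sum_la_l=0$, so that
\begin{equation}\label{eq:gram}
\nabla a_l\cdot\nabla a_{l'}=\frac12\Big(\delta_{ll'}-\frac1{m+1}\Big).
\end{equation}
The point~$\bar x:=x+\frac r2(\nabla a_i+\nabla a_j)$ satisfies~$|\bar x-x|\le\frac r2$ and~$|a_{ij}(\bar x)|\le\frac r{40}$. For~$l\ne i,j$ we have~$a_{il}(\bar x)\ge\frac r4-\frac r{40}$, so~$B_{r/8}(\bar x)$ meets only~$E_i$ and~$E_j$. By~\eqref{eq:close}, the point~$\bar x+\frac r{16}\nabla a_{ij}$ is not in~$E_j$, and~$\bar x-\frac r{16}\nabla a_{ij}$ is not in~$E_i$. The segment between them contains the desired point.
\end{proof}

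\begin{lemma}\label{lem:compare}
Let~$x\in M_{ij}$, and let~$\E$ be $\sigma$-close to both~$a$ and~$b$ in~$B_r(x)$. Then
$$|a_{ij}(x)|+|b_{ij}(x)|+r|\nabla a_{ij}-\nabla b_{ij}|\le C\sigma.$$
\end{lemma}

\begin{proof}
By~\eqref{eq:close}, $|a_{ij}|\le\sigma$ and~$|b_{ij}|\le\sigma$ on~$M_{ij}\cap B_r(x)$. So we may assume that~$\sigma\le r/40$ and~$v:=\nabla a_{ij}-\nabla b_{ij}\ne0$. Take~$z$ from Lemma~\ref{lem:find}. At the point~$z+\frac{r}{32}\frac v{|v|}$ we have
$$a_{ij}\ge\frac{r|v|}{64}-\sigma\qquad\text{and}\qquad b_{ij}\le\sigma-\frac{r|v|}{64}.$$
This point is in~$E_j$, where~$a_{ij}\le\sigma$, or in~$E_i$, where~$b_{ij}\ge-\sigma$. In both cases~$r|v|\le128\sigma$.
\end{proof}

A power decay of the flatness produces a chart. This is a purely geometric fact, which we prove in Appendix~\ref{app:B}.

\begin{prop}\label{prop:chart}
There exist~$\eta_0,c,C>0$ with the following property. Suppose that~$\eta\in(0,\eta_0]$ and
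$$\beta(x,r)\le\eta r^{1/2}\qquad\text{for all }x\in B_{1/2}\text{ and }r\le\tfrac12.$$
Then~$\E$ has a Plateau chart~$(a,\Phi)$ in~$B_c$ such that~$\E$ is $\eta$-close to~$a$ in~$B_{1/2}$ and
$$\|\Phi-\id\|_{C^{1,1/2}(\R^n)}\le C\eta\le\tfrac12.$$
\end{prop}

\subsection{Euler-Lagrange inequalities}

We use the following result for sets.

\begin{theorem}[Theorem 2.6, \cite{DVV24}]\label{th:DVV}
Let~$\lambda\ge0$, and suppose that
$$\LL(A,F)-\LL(A,F^c\setminus A)\le\lambda|A|\qquad\text{for all }A\subseteq F^c\cap\Omega.$$
If~$F$ has an interior tangent ball at~$z\in\partial F\cap\Omega$, then
$$\limsup_{\delta\to0}\int_{\R^n\setminus B_\delta(z)}\frac{\chi_F(x)-\chi_{F^c}(x)}{|x-z|^{n+s}}\,dx\le\lambda.$$
\end{theorem}

We call~$z$ a \emph{touching point} for~$(i,j)$ if it lies in~$E_i$ and~$E_j$, in no other chamber, and on the boundary of an open ball disjoint from~$E_j$.

\begin{prop}[Euler-Lagrange inequality]\label{prop:EL}
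Let~$\E$ be $\Lambda$-minimal in~$\Omega$, and let~$z\in\Omega$ be a touching point for~$(i,j)$. Then
\begin{equation}\label{eq:EL}
\limsup_{\delta\to0}\int_{\R^n\setminus B_\delta(z)}(\chi_{E_i}-\chi_{E_j})(x)\,K(x-z)\,dx\le\Lambda.
\end{equation}
\end{prop}

\begin{proof}
Let~$W$ be the union of the other chambers. The function~$V(x):=\int_W|x-y|^{-n-s}\,dy$ is continuous near~$z$. Let~$\rho$ be small and~$A\subseteq E_j\cap B_\rho(z)$. Transferring~$A$ to the $i$-th chamber, we find
$$\LL(A,E_i)-\LL(A,E_j\setminus A)\le\frac{\Lambda}{1-s}|A|.$$
Thus Theorem~\ref{th:DVV} applies in~$B_\rho(z)$ to~$F:=E_i\cup W$, with~$\lambda:=\frac\Lambda{1-s}+\sup_{B_\rho(z)}V$. The contribution of~$W$ to the integral in that theorem is~$V(z)$. We subtract it and let~$\rho\to0$.
\end{proof}

We now localize~\eqref{eq:EL}. Fix a smooth nonincreasing function~$\chi$, equal to~$1$ on~$[0,\frac12]$ and to~$0$ on~$[1,+\infty)$, and set~$K^\rho(h):=\chi(|h|/\rho)K(h)$. We say that~$\E$ has \emph{curvature at most~$\kappa$ at range~$\rho$} in~$U$ if~\eqref{eq:EL} holds at all touching points in~$U$, with~$K^\rho$ and~$\kappa$ in place of~$K$ and~$\Lambda$. A $1$-minimal partition has curvature at most~$C$ at range~$1$. A dilation by~$1/r$ changes~$(\kappa,\rho)$ into~$(\kappa r^s,\rho/r)$.

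The cost of changing the range is linear in the flatness, even in the presence of junctions.

\begin{lemma}\label{lem:tail}
Let~$z\in M_{ij}$ and~$0<\rho<R$. Then
$$\Big|\int_{\R^n}(\chi_{E_i}-\chi_{E_j})(x)\,(K^R-K^\rho)(x-z)\,dx\Big|\le C(1-s)\sum_r r^{-s}\beta(z,r),$$
where the sum runs over the radii~$r=R,\frac R2,\frac R4,\dots$ larger than~$\rho$.
\end{lemma}

\begin{proof}
The kernel~$K^R-K^\rho$ is a sum of radial kernels, one for each such~$r$, supported in~$\overline{B_r}$ and bounded by~$C(1-s)r^{-n-s}$. Let~$\E$ be $\sigma$-close to~$a$ in~$B_r(z)$. Translating~$a$ and doubling~$\sigma$, we may assume that~$a_{ij}(z)=0$. The reflection across~$\{a_{ij}=0\}$ exchanges~$A_i$ and~$A_j$, so~$\chi_{A_i}-\chi_{A_j}$ has zero integral against a radial kernel centered at~$z$. In~$B_r(z)$, the chambers differ from the cells only in the slabs~$\{|a_{ll'}|\le\sigma\}$, whose measure there is at most~$C\sigma r^{n-1}$.
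\end{proof}

\section{Improvement of flatness at the junctions}\label{sec:decay}

This section contains the core of the argument, which is the next result. It holds in every dimension.

\begin{theorem}[Improvement of flatness]\label{th:decay}
There exist~$\delta_0,C>0$ with the following property. Let~$s\ge1-\delta_0$, let~$\E$ be $1$-minimal in~$B_2$, and suppose that~$\beta(x,r)\le\delta_0$ for all~$x\in B_1$ and~$r\le1$.

Then~$\beta(x,r)\le Cr^{1/2}$ for all~$x\in B_{1/2}$ and~$r\le\frac12$.
\end{theorem}

\subsection{Selection of a scale}

We denote by~$\beta_k$ and~$M^k_{ij}$ the flatness and the interfaces of~$\E^k$. Kernels associated with~$\E^k$ have exponent~$s_k$.

\begin{definition}\label{def:critical}
Let~$s_k\to1$, $\epsilon_k\to0^+$ and~$R_k\to+\infty$. Partitions~$\E^k$, almost minimal in~$B_{2R_k}$, form a \emph{critical sequence} if:
\begin{enumerate}
\item $\beta_k(x,r)\le4\epsilon_k\max\{1,r^{1/2}\}$ for all~$x\in B_{R_k}$ and~$0<r\le R_k$;
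\item $\E^k$ has curvature at most~$o(\epsilon_k)$ at range~$1$ in~$B_{R_k}$;
\item $\beta_k(x_k,1)=\epsilon_k$ for some bounded sequence~$x_k$.
\end{enumerate}
\end{definition}

By Lemma~\ref{lem:tail}, along a critical sequence, and uniformly in~$\rho\in(0,1]$,
\begin{equation}\label{eq:range}
\E^k\text{ has curvature at most }o(\epsilon_k)\rho^{-s_k}\text{ at range $\rho$ in }B_{R_k}.
\end{equation}

\begin{lemma}\label{lem:select}
Let~$s_k\to1$, $\delta_k\to0^+$ and~$\kappa_k\ge\delta_k$. Let~$\E^k$ be almost minimal in~$B_2$, with curvature at most~$\kappa_k$ at range~$1$ in~$B_1$, and with~$\beta_k(x,r)\le\delta_k$ for~$x\in B_1$ and~$r\le1$. Suppose that
$$\beta_k(z_k,t_k)\ge k\kappa_kt_k^{1/2}\qquad\text{for some }z_k\in B_{1/2}\text{ and }t_k\in(0,\tfrac12].$$
Then suitable rescalings~$(\E^k-y_k)/r_k$ form a critical sequence, with~$B_{2R_kr_k}(y_k)\subseteq B_1$ and
\begin{equation}\label{eq:small}
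\kappa_kR_k^{-1/2}=o(\epsilon_k).
\end{equation}
\end{lemma}

\begin{proof}
Let~$d(x):=1-|x|$ and
$$S_k:=\sup\left\{\frac{\beta_k(x,r)}{t_k^{1/2}+(r/d(x))^{1/2}}\ :\ x\in B_1,\ 0<r\le d(x)\right\}.$$
The term~$t_k^{1/2}$ makes~$S_k$ finite, and by assumption~$S_k\ge k\kappa_k/3$. Choose~$(y_k,r_k)$ at which the quotient is at least~$S_k/2$, and set~$\epsilon_k:=\beta_k(y_k,r_k)$ and~$R_k:=d(y_k)/(2r_k)$. Then
$$\kappa_k\ge\delta_k\ge\epsilon_k\ge\frac{S_k}2\big(t_k^{1/2}+(2R_k)^{-1/2}\big).$$
This gives~$\epsilon_k\to0$, $R_k\to+\infty$ and~\eqref{eq:small}.

If~$|x-y_k|<R_kr_k$, then~$d(x)\ge R_kr_k$. So, for~$\rho\le R_k$,
$$\beta_k(x,\rho r_k)\le S_k\big(t_k^{1/2}+(\rho/R_k)^{1/2}\big)\le4\epsilon_k\max\{1,\rho^{1/2}\},$$
which is~(i). For~$R_k<\rho\le1/r_k$ and~$k$ large, we also have~$\beta_k(x,\rho r_k)\le\kappa_k\le\epsilon_k\rho^{1/2}$, by~\eqref{eq:small}.

The rescaled partition has curvature at most~$\kappa_kr_k^{s_k}\le\kappa_kR_k^{-1/2}=o(\epsilon_k)$ at range~$1/r_k$. By Lemma~\ref{lem:tail} and the last two bounds, passing to range~$1$ costs at most~$C(1-s_k)\epsilon_k$, since~$s_k\ge3/4$. This is~(ii). Finally, (iii) holds with~$x_k=0$.
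\end{proof}

\subsection{The linearized problem}

An \emph{infinitesimal motion} of a model~$a$ is a family of functions~$\ell_{ij}=\nabla a_{ij}\cdot\xi$, where~$\xi$ is an affine vector field with skew-symmetric differential. We use the same name for the restrictions of the~$\ell_{ij}$ to the faces.

\begin{prop}\label{prop:lin}
Consider a critical sequence. Up to a subsequence and rigid motions, there are a model~$a$ of order~$m\ge1$, whose spine contains the origin, and continuous functions~$w_{ij}=-w_{ji}$ on the faces~$F_{ij}$, such that:
\begin{enumerate}
\item for every~$R$ and large~$k$, $\E^k$ is $C_R\epsilon_k$-close to~$a$ in~$B_R$; moreover, $-a_{ij}(z_k)/\epsilon_k\to w_{ij}(x)$ whenever~$z_k\in M^k_{ij}$ and~$z_k\to x$;
\item $w_{ij}+w_{jl}+w_{li}=0$ on~$A_i\cap A_j\cap A_l$;
\item for every~$x$ in the spine and~$r>0$ there is an infinitesimal motion~$\ell$ with
$$|w_{ij}-\ell_{ij}|\le5\max\{r,r^{3/2}\}\qquad\text{on }F_{ij}\cap B_r(x),$$
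and consequently~$|w_{ij}(x)|\le C(1+|x|)^{3/2}$;
\item each~$w_{ij}$ is harmonic in the relative interior of~$F_{ij}$;
\item $w$ is not an infinitesimal motion.
\end{enumerate}
\end{prop}

\begin{proof}
Let~$b^{k,x,r}$ be a model to which~$\E^k$ is $5\epsilon_k\max\{r,r^{3/2}\}$-close in~$B_r(x)$.
\smallskip

\emph{Step 1: the reference model.} Take~$\rho_k\to+\infty$ with~$\rho_k\le R_k$ and~$\epsilon_k\rho_k^{3/2}\to0$. Let~$\bar a$ be a limit of~$b^{k,0,\rho_k}$, with index set~$I$. Then~$\E^k$ is $o(1)$-close to~$\bar a$ in every ball. The order of~$\bar a$ is not zero, because~$\beta_k(x_k,1)>0$. By Lemma~\ref{lem:find}, the interfaces~$M^k_{ij}$ converge to the faces of~$\bar a$, locally in the Hausdorff sense.

Fix~$\bar x$ in the spine of~$\bar a$, and let~$a^k$ be the restriction of~$b^{k,\bar x,1}$ to~$I$. We apply Lemma~\ref{lem:compare} at points of~$M^k_{ij}$ tending to~$\bar x$. It shows that~$a^k\to\bar a$ and that~$|b^{k,\bar x,R}_{ij}-a^k_{ij}|\le C_R\epsilon_k$ in~$B_R(\bar x)$, for~$i,j\in I$ and~$R\ge1$. Thus~$\E^k$ is $C_R\epsilon_k$-close to~$a^k$ in this ball.

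Models with the same index set are congruent. After a bounded sequence of rigid motions, and halving~$R_k$, we may therefore assume that~$a^k=a$ is fixed, with the origin in its spine.
\smallskip

\emph{Step 2: proof of (i).} Let~$z\in M^k_{ij}\cap B_R$ and~$r\le1$. Using Lemma~\ref{lem:compare} at all dyadic scales between~$r$ and~$1$, we get
\begin{equation}\label{eq:log}
|\nabla b^{k,z,r}_{ij}-\nabla a_{ij}|\le C_R\epsilon_k(1+|\log r|).
\end{equation}
Since~$|b^{k,z,r}_{ij}|\le5\epsilon_kr$ on~$M^k_{ij}\cap B_r(z)$, the oscillation of~$a_{ij}/\epsilon_k$ on this set is at most~$C_Rr(1+|\log r|)$. So the restrictions of~$-a_{ij}/\epsilon_k$ to~$M^k_{ij}$ are locally bounded and equicontinuous. The Ascoli-Arzel\`a Theorem gives~(i).
\smallskip

\emph{Step 3: proof of (ii) and (iii).} Fix~$x$ and~$r$. By Lemma~\ref{lem:compare}, every subsequence has a further subsequence along which, for all faces~$F_{ij}$ containing~$x$,
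\begin{equation}\label{eq:ell}
\frac{b^{k,x,r}_{ij}-a_{ij}}{\epsilon_k}\to\ell_{ij},\qquad\text{and so}\qquad
|w_{ij}-\ell_{ij}|\le5\max\{r,r^{3/2}\}\ \text{ on }F_{ij}\cap B_r(x).
\end{equation}
The affine functions~$\ell_{ij}$ satisfy~$\ell_{ij}+\ell_{jl}+\ell_{li}=0$. Letting~$r\to0$, we obtain~(ii).

If~$x$ is in the spine, the same identity allows us to write~$\ell_{ij}=\nabla a_{ij}\cdot\xi$. Here~$\xi$ is affine, with values in the orthogonal complement~$V$ of the spine. From~$|\nabla b^{k,x,r}_{ij}|=1$ we get~$\nabla a_{ij}\cdot D\xi\,\nabla a_{ij}=0$ for all~$i,j$. By polarization, $D\xi$ is skew-symmetric on~$V$. Adding to~$\xi$ a component along the spine, we make~$D\xi$ skew-symmetric on~$\R^n$. This proves the first part of~(iii). The growth bound follows by comparing the affine functions given by~$x=0$ and~$r=1,2,4,\dots$
\smallskip

\emph{Step 4: proof of (iv).} Let~$\bar x$ be in the relative interior of~$F_{ij}$, and choose coordinates~$(x',x_n)$ with~$x_n=-a_{ij}$. For large~$k$, a small closed cylinder~$Z$ centered at~$\bar x$ meets only~$E^k_i$ and~$E^k_j$. Let~$\varphi$ be a quadratic polynomial such that~$w_{ij}-\varphi$ has a strict minimum at~$\bar x$ on~$F_{ij}\cap Z$.

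Let~$z_k$ minimize~$x_n-\epsilon_k\varphi(x')$ on~$E^k_j\cap Z$. The points just below~$z_k$ are in~$E^k_i$, so~$z_k\in M^k_{ij}$, and~$z_k\to\bar x$ by~(i). In~$Z$, the region below the translate of the graph of~$\epsilon_k\varphi$ through~$z_k$ avoids~$E^k_j$. Hence~$z_k$ is a touching point for~$(i,j)$.

Fix a small~$\rho$. We bound the integral in~\eqref{eq:range} from below by the one for this region, and subtract the one for its tangent half-space, which is zero. This gives
\begin{align*}
o(\epsilon_k)&\ge2\int_{\R^{n-1}}\int_{\epsilon_k\nabla\varphi(z_k')\cdot h'}^{\epsilon_k(\varphi(z_k'+h')-\varphi(z_k'))}K^\rho(h',h_n)\,dh_n\,dh'\\
&=\epsilon_k\int_{\R^{n-1}}(D^2\varphi\,h'\cdot h')\,K^\rho(h',0)\,dh'+O(\epsilon_k^2)
=\epsilon_k\big(\omega_{n-1}\Delta\varphi+o(1)\big),
\end{align*}
where~$\omega_{n-1}$ is the volume of the unit ball of~$\R^{n-1}$. We used that~$(1-s_k)\int_0^\rho r^{-s_k}\,dr\to1$. Thus~$\Delta\varphi\le0$, and~$w_{ij}$ is superharmonic in the viscosity sense. So is~$w_{ji}=-w_{ij}$, and~(iv) follows.
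\smallskip

\emph{Step 5: proof of (v).} Suppose that~$w_{ij}=\nabla a_{ij}\cdot\xi$ on the faces, with~$D\xi$ skew-symmetric. Composing~$a$ with the flow of~$\xi$ at time~$\epsilon_k$, we get models~$\tilde a^k$ with
$$\tilde a^k_{ij}=a_{ij}+\epsilon_k\nabla a_{ij}\cdot\xi+O(\epsilon_k^2)\qquad\text{on bounded sets}.$$
We claim that~$\E^k$ is $o(\epsilon_k)$-close to~$\tilde a^k$ in every ball. This contradicts~$\beta_k(x_k,1)=\epsilon_k$.

If the claim fails, then along a subsequence there are~$i,j\in I$, $\delta>0$ and points~$z_k\in E^k_i$ such that~$z_k\to x$ and~$\tilde a^k_{ij}(z_k)\le-\delta\epsilon_k$. Then~$x\in A_i$ and~$a_{ij}(x)\le0$, so~$x\in F_{ij}$. For~$r\le1$ we have~$b^{k,x,r}_{ij}(z_k)\ge-5\epsilon_kr$. By~\eqref{eq:ell},
$$\frac{(\tilde a^k_{ij}-b^{k,x,r}_{ij})(z_k)}{\epsilon_k}\to w_{ij}(x)-\ell_{ij}(x)\ge-5r.$$
Hence~$\delta\le10r$ for every~$r\le1$, which is impossible.
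\end{proof}

\subsection{The case of two chambers}

We can already treat a single interface. For what follows, it is essential that the estimate is linear in~$\epsilon$.

\begin{prop}\label{prop:two}
There exist~$\delta_1,C>0$ with the following property. Let~$s\ge1-\delta_1$ and~$0<\epsilon\le\delta_1$. Let~$\E$ be almost minimal in~$B_2$, with curvature at most~$\epsilon$ at range~$1$ in~$B_1$. Suppose that only two chambers meet~$B_1$, and that~$\beta(x,r)\le\epsilon$ for~$x\in B_1$ and~$r\le1$.

Then~$\beta(x,r)\le C\epsilon r^{1/2}$ for all~$x\in B_{1/2}$ and~$r\le\frac12$.
\end{prop}

\begin{proof}
Otherwise we can apply Lemma~\ref{lem:select}, with~$\delta_k=\kappa_k$, to a sequence of counterexamples. In Proposition~\ref{prop:lin} we then have~$m=1$. The function~$w_{ij}$ is harmonic on a hyperplane and grows at most like~$|x|^{3/2}$. So it is affine, hence an infinitesimal motion, against~(v).
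\end{proof}

\subsection{The balancing condition}

The inequalities~\eqref{eq:EL} concern only points which lie in two chambers. To see that the angles are preserved to first order, we move the junction itself.

\begin{prop}\label{prop:balance}
In Proposition~\ref{prop:lin}, suppose also that~$\E^k$ is $\Lambda_k$-minimal in~$B_{R_k}$, with
\begin{equation}\label{eq:minimal}
\Lambda_k+R_k^{-s_k}=o(\epsilon_k).
\end{equation}
Then, near any point lying in exactly three cells~$A_i,A_j,A_l$, the functions~$w_{ij},w_{jl},w_{li}$ are smooth up to the common edge, and their inner conormal derivatives agree on it.
\end{prop}

\begin{proof}
We call the three indices~$1,2,3$, and let~$\mu$ range over the pairs~$12,23,31$. We use coordinates~$x=(p,y)\in\R^2\times\R^{n-2}$ centered at the given point, in which the edge is~$\{p=0\}$. Near the origin, the face~$F_\mu$ is~$\{(te_\mu,y):t\ge0\}$, where the~$e_\mu$ are unit vectors with~$\sum_\mu e_\mu=0$. We set~$\nu_\mu:=-\nabla a_\mu$, and regard~$w_\mu$ as a function of~$(t,y)$.

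Fix~$r_*\le1/4$ such that~$B_{4r_*}$ meets no other cell. In this proof, $k$ is large and constants may depend on the point and on~$r_*$.
\smallskip

\emph{Step 1: the area near the junction.} Let
$$d(x):=\max_{i=1,2,3}\dist(x,E^k_i),\qquad M:=B_{r_*}\cap\bigcup_\mu M^k_\mu.$$
By Proposition~\ref{prop:lin}(i), $d(x)\le|p|+C\epsilon_k$ in~$B_{r_*}$. We claim that, for~$t\le1$,
\begin{equation}\label{eq:cover}
\{d\le t\}\cap B_{r_*}\text{ is covered by }Ct^{3/2-n}\text{ balls of radius }t.
\end{equation}
Indeed, let~$\theta\in(0,1)$, $r\le r_*$ and~$t\le\theta r$. Let~$x\in B_{r_*}$ with~$d(x)\le t$, and put~$b:=b^{k,x,2r}$. On~$\{d\le t\}\cap B_r(x)$ we have~$|b_\mu|\le\theta r+10\epsilon_kr$ for all~$\mu$. So this set is within distance~$C\theta r$ of the $(n-2)$-plane~$\{b_1=b_2=b_3\}$. Its part in~$B_{r_*}$ is thus covered by~$C\theta^{2-n}$ balls of radius~$\theta r$, centered in~$\{d\le t\}\cap B_{r_*}$. We fix~$\theta$ so that~$C\theta^{2-n}\le\theta^{3/2-n}$, and iterate. This proves~\eqref{eq:cover}.

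Now let~$z\in M\cap M^k_\mu$ with~$d:=d(z)>0$. The ball~$B_d(z)$ meets only two chambers. By~\eqref{eq:range}, Proposition~\ref{prop:two} applies to~$(\E^k-z)/d$, with~$\epsilon=4\epsilon_k$. By Proposition~\ref{prop:chart}, $M^k_\mu\cap B_{cd}(z)$ is a $C^{1,1/2}$-hypersurface of area at most~$Cd^{n-1}$. By Lemma~\ref{lem:compare} and~\eqref{eq:log}, its unit normal~$\nu$, oriented like~$\nu_\mu$, satisfies
\begin{equation}\label{eq:tilt}
|\nu-\nu_\mu|\le C\epsilon_k(1+|\log d|)\qquad\text{and}\qquad[\nu]_{C^{1/2}}\le C\epsilon_kd^{-1/2}.
\end{equation}
The set~$\{d=0\}$ is $\HH^{n-1}$-null by~\eqref{eq:cover}. Summing over the dyadic values of~$d$, we obtain
$$\HH^{n-1}(M\cap\{d\le t\})\le Ct^{1/2}.$$
In particular, the chambers have bounded perimeter in~$B_{r_*}$.

Fix~$\tau\in(0,r_*/10)$. For unit vectors~$e$ parallel to the edge we have~$\nu_\mu\cdot e=0$. So the last estimate and~\eqref{eq:tilt} give
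\begin{equation}\label{eq:BV}
\int_{M\cap\{|p|<3\tau\}}|\nu\cdot e|\,d\HH^{n-1}\le C\epsilon_k\tau^{1/4}.
\end{equation}
Away from the edge, \eqref{eq:tilt} shows that~$M^k_\mu$ is the graph, in the direction~$\nu_\mu$, of a function~$f^k_\mu$ on~$F_\mu$, and that
\begin{equation}\label{eq:C1}
f^k_\mu/\epsilon_k\to w_\mu\qquad\text{locally in }C^1.
\end{equation}

\emph{Step 2: the first variation.} Let~$t(p)$ be positively $1$-homogeneous and smooth outside the origin, with~$|p|/2\le t(p)\le|p|$. We choose it so that~$t(p)=p\cdot e_\mu$ when the angle between~$p$ and~$e_\mu$ is at most~$\pi/6$. Let~$\phi(t):=\chi(t/\tau)$, let~$\zeta(y)$ be smooth and supported in~$\{|y|<r_*/2\}$, and let~$v\in\R^2\times\{0\}$. We consider
$$X(p,y):=\phi(t(p))\,\zeta(y)\,v.$$
By the perimeter bound, the map~$\id+\lambda X$ changes the partition on a set of measure at most~$C_X|\lambda|$. Almost minimality, used for both signs of~$\lambda$, shows that the derivative of the energy at~$\lambda=0$ is~$O(\Lambda_k)$. By a change of variables, this derivative is
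\begin{equation}\label{eq:firstvar}
\frac12\iint\one_{\{u(x)\ne u(z)\}}\Big(\dive_x\big(X(x)K(x-z)\big)+\dive_z\big(X(z)K(x-z)\big)\Big)\,dx\,dz,
\end{equation}
where~$u$ is the label function of~$\E^k$.

Set~$\rho:=\tau/100$ and~$K':=K-K^\rho$. By the Divergence Theorem, the contribution of~$K'$ to~\eqref{eq:firstvar} is
$$-\sum_i\int_{E^k_i}\dive\big(X\,(K'*\chi_{E^k_i})\big)\,dx
=-\sum_{\mu=ij}\int_{M^k_{ij}}K'*(\chi_{E^k_i}-\chi_{E^k_j})\;X\cdot\nu\,d\HH^{n-1}.$$
By Lemma~\ref{lem:tail} with~$R=R_k$, the last convolution is bounded on~$M^k_{ij}\cap B_{r_*}$ by~$C_\tau(1-s_k)\epsilon_k+CR_k^{-s_k}$. In view of~\eqref{eq:minimal}, the contribution of~$K^\rho$ to~\eqref{eq:firstvar} is therefore~$o(\epsilon_k)$.

To rewrite this contribution, let~$\widetilde K(h):=-h\cdot\nabla K^\rho(h)$ and~$\hat h:=h/|h|$. For a matrix field~$G$, define
\begin{align*}
S_G(x,h)&:=\big(\tr G(x)+\tr G(x+h)\big)K^\rho(h)-\widetilde K(h)\int_0^1\hat h\cdot G(x+\lambda h)\hat h\,d\lambda,\\
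\mathcal T(G)&:=\frac12\iint\one_{\{u(x)\ne u(x+h)\}}\,S_G(x,h)\,dx\,dh.
\end{align*}
What we have proved is that
\begin{equation}\label{eq:T}
\mathcal T(G_1)+\mathcal T(G_2)=o(\epsilon_k),\qquad\text{where}\quad
G_1:=\phi\,v\otimes\nabla\zeta,\quad G_2:=\zeta\,v\otimes\nabla(\phi\circ t).
\end{equation}
The kernel~$\widetilde K$ is radial, with~$0\le\widetilde K\le CK\chi_{B_\rho}$, and it equals~$(n+s_k)K$ in~$B_{\rho/2}$. So the measures~$|h|\widetilde K\,dh$ have mass bounded independently of~$\tau$. As~$k\to+\infty$, they converge to a fixed positive multiple of the Dirac mass at the origin.
\smallskip

\emph{Step 3: the term~$G_1$.} Since~$\tr G_1=0$, a translation in~$x$ gives
$$\mathcal T(G_1)=-\frac12\int_0^1\!\!\iint\widetilde K(h)\;\hat h\cdot G_1(x)\hat h\;\one_{\{u(x-\lambda h)\ne u(x+(1-\lambda)h)\}}\,dx\,dh\,d\lambda.$$
Let~$h^*$ be obtained from~$h$ by changing the sign of its $y$-component. The factor~$\hat h\cdot G_1(x)\hat h$ is bounded independently of~$\tau$, and is odd under~$h\mapsto h^*$. The indicator function can change under this map only if
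$$u(x-\lambda h)\ne u(x-\lambda h^*)\qquad\text{or}\qquad u(x+(1-\lambda)h)\ne u(x+(1-\lambda)h^*).$$
In each case the two points differ by a vector parallel to the edge, of length at most~$2|h|$. By~\eqref{eq:BV}, the points~$x$ in the support of~$X$ for which this happens have measure at most~$C|h|\epsilon_k\tau^{1/4}$. Therefore
\begin{equation}\label{eq:G1}
|\mathcal T(G_1)|\le C\epsilon_k\tau^{1/4},
\end{equation}
where~$C$ depends on~$v$ and~$\zeta$, but not on~$\tau$.
\smallskip

\emph{Step 4: the term~$G_2$.} A pair~$(x,x+h)$ contributes only if~$|h|<\rho$ and the segment between its points meets both an interface and~$\{\tau/2\le t(p)\le\tau\}$. Such a segment lies near a single face~$F_\mu$, in the region where~$t(p)=p\cdot e_\mu$. There we use coordinates~$(x',x_n)$, with~$x'=(t,y)$ and~$x_n=x\cdot\nu_\mu$. Then
$$G_2=g(x')\,v\otimes e_\mu,\qquad g(t,y):=\phi'(t)\zeta(y),$$
and~$S_{G_2}$ does not depend on~$x_n$. For fixed~$x'$ and~$h$, the values of~$x_n$ with~$u(x)\ne u(x+h)$ fill an interval of length~$|h_n-D|$, where
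$$D:=f^k_\mu(x'+h')-f^k_\mu(x'),\qquad|D|\le C_\tau\epsilon_k|h'|.$$
So the face contributes~$\frac12\iint|h_n-D|\,S_{G_2}\,dx'\,dh$. We expand
$$|h_n-D|=|h_n|-D\sign h_n+Q,\qquad|Q|\le2|D|\,\one_{\{|h_n|\le|D|\}}.$$

By the symmetry of the kernels, the term~$|h_n|$ gives~$c_k\,(v\cdot e_\mu)\int g$, with~$c_k$ independent of~$\mu$. These terms add up to zero. The term~$Q$ is bounded by
$$C_\tau\epsilon_k^2\int_{\{|h'|<\rho\}}|h'|^2K(h',0)\,dh'\le C_\tau\epsilon_k^2.$$
The remaining term sees only the part of~$S_{G_2}$ which is odd in~$h_n$, and equals
$$\frac{v\cdot\nu_\mu}2\iint D\,\frac{|h_n|\,(h'\cdot e_\mu)}{|h|^2}\,\widetilde K(h)\int_0^1g(x'+\lambda h')\,d\lambda\,dx'\,dh.$$
We divide by~$\epsilon_k$, and use~\eqref{eq:C1} and the concentration of~$|h|\widetilde K\,dh$. For a dimensional constant~$c_n>0$, we obtain
\begin{equation}\label{eq:G2}
\lim_{k\to+\infty}\frac{\mathcal T(G_2)}{\epsilon_k}=c_n\iint\partial_tq\;\phi'(t)\,\zeta(y)\,dt\,dy,\qquad\text{where }q:=\sum_\mu(v\cdot\nu_\mu)\,w_\mu.
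\end{equation}

\emph{Step 5: conclusion.} Let~$\psi(t):=\int q(t,y)\zeta(y)\,dy$. As~$q$ is harmonic, $\psi''=-\int q\,\Delta\zeta\,dy$, so~$\psi$ is~$C^2$ up to~$t=0$. By~\eqref{eq:T}, \eqref{eq:G1} and~\eqref{eq:G2}, we have~$|\int\psi'\phi'\,dt|\le C\tau^{1/4}$. Letting~$\tau\to0$, we find~$\psi'(0)=0$.

This holds for every~$\zeta$, so the even extension of~$q$ across~$\{t=0\}$ is harmonic near the origin in the sense of distributions. As~$v$ varies, $q$ ranges over all combinations of the~$w_\mu$ whose coefficients have zero sum. On the other hand, $\sum_\mu w_\mu$ vanishes on the edge by Proposition~\ref{prop:lin}(ii), so its odd extension is harmonic. The statement follows.
\end{proof}

\subsection{A Liouville theorem and proof of Theorem~\ref{th:decay}}

\begin{prop}\label{prop:liouville}
Let~$w$ be continuous on the faces of a model of order~$m\in\{1,2,3\}$. Suppose that it satisfies (ii), (iii) and~(iv) of Proposition~\ref{prop:lin}, and the conclusion of Proposition~\ref{prop:balance}. Then~$w$ is an infinitesimal motion.
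\end{prop}

\begin{proof}
The case~$m=1$ was seen in the proof of Proposition~\ref{prop:two}.

Let~$m=2$, and use the notation of the last proof. The sum of the~$w_\mu$ has an odd harmonic extension, and their differences have even harmonic extensions. By the growth bound, these extensions are affine. Hence~$w_\mu=ct+\nu_\mu\cdot(b+By)$, for a number~$c$, a vector~$b$ and a matrix~$B$. The first term comes from a rotation about the edge, and the second from the field~$(b+By,-B^Tp)$.

Let~$m=3$, and write~$x=(p,y)\in\R^3\times\R^{n-3}$ and~$r:=|p|$. The faces cut on the unit sphere of~$\R^3$ a complete graph with four vertices. Its six arcs have length
$$\vartheta=\arccos(-1/3)<2\pi/3.$$
We attach the value~$w_{ij}$ to the arc in~$F_{ij}$ oriented with~$A_i$ on its left. In this way, $w(r\,\cdot,y)$ is a function~$f$ on oriented arcs which changes sign with the orientation. The conditions on the edges say that, at each vertex, the three outgoing values of~$f$ have zero sum and the three outgoing derivatives agree. With these conditions, $f\mapsto-f''$ is a nonnegative self-adjoint operator with discrete spectrum. We compute its lowest eigenvalues~$\gamma^2$, by the standard reduction to the adjacency matrix~\cite{vB85}.

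For~$\gamma=0$, the eigenfunctions are the constant flows with zero sum at each vertex, which form a space of dimension~$3$. Let now~$0<\gamma\vartheta<\pi$. Then~$F:=f'$ is a continuous function on the graph, with~$F''=-\gamma^2F$, and it is determined by its values~$F_1,\dots,F_4$ at the vertices. Since~$f=-F'/\gamma^2$, the zero sum condition reads
$$\sum_{l'\ne l}F_{l'}=3\cos(\gamma\vartheta)\,F_l\qquad\text{for }l=1,\dots,4.$$
The adjacency matrix has eigenvalues~$3$ and~$-1$, the latter with multiplicity~$3$. So~$\cos(\gamma\vartheta)=-1/3$, that is~$\gamma=1$, with multiplicity~$3$. All other eigenvalues have~$\gamma\ge\pi/\vartheta>3/2$.

The functions~$\nabla a_{ij}\cdot b$ and~$\nabla a_{ij}\cdot Ap$, with~$b\in\R^3$ and~$A$ skew-symmetric, satisfy the conditions at the vertices. They are eigenfunctions with~$\gamma=0$ and~$\gamma=1$ respectively. Each family has dimension~$3$, so they fill these two eigenspaces.

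Let~$c(r,y)$ be the coefficient of~$w(r\,\cdot,y)$ along an eigenfunction. It is locally bounded, grows at most like~$|x|^{3/2}$, and solves
$$c_{rr}+\frac{c_r}r-\frac{\gamma^2}{r^2}c+\Delta_yc=0\qquad\text{for }r>0.$$
If~$\gamma\in\{0,1\}$, then~$c(r,y)\cos(\gamma\theta)$ is harmonic in~$\R^2\times\R^{n-3}$ outside~$\{r=0\}$, where~$(r,\theta)$ are polar coordinates in~$\R^2$. The singularity is removable, so this function is affine. Thus~$c$ is an affine function of~$y$ if~$\gamma=0$, and a multiple of~$r$ if~$\gamma=1$.

If~$\gamma>3/2$, the eigenfunction is orthogonal to all infinitesimal motions. By~(iii), $|c(r,y)|\le C\max\{r,r^{3/2}\}$ uniformly in~$y$. For~$\delta>0$, the solution~$\pm c-\delta(r^\gamma+r^{-\gamma})$ is then bounded above, and negative for~$r$ outside a compact subset of~$(0,+\infty)$. By the maximum principle it is nonpositive. Letting~$\delta\to0$, we get~$c=0$.

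We conclude that~$w_{ij}=\nabla a_{ij}\cdot(b+By+Ap)$, which is an infinitesimal motion.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:decay}]
If the statement is false, we take a sequence of counterexamples with~$s_k\to1$ and~$\delta_k\to0$. By Proposition~\ref{prop:EL}, we can apply Lemma~\ref{lem:select} with~$\kappa_k$ equal to a constant. The rescaled partitions are $r_k^{s_k}$-minimal and~$r_k\le1/R_k$, so~\eqref{eq:small} gives~\eqref{eq:minimal}. By Propositions~\ref{prop:balance} and~\ref{prop:liouville}, the limit~$w$ is an infinitesimal motion. This contradicts Proposition~\ref{prop:lin}(v).
\end{proof}

\section{Flatness at all scales and proofs of Theorems~\ref{th:main} and~\ref{th:eps}}

\subsection{Classical minimizers}

We recall some standard facts on classical minimizers, see~\cite[Part~IV]{Mag12} and~\cite{Whi97,LM17,CES22}. They satisfy density estimates and form a compact class. The ratio~$r^{1-n}P(\E,B_r(x))$ is nondecreasing in~$r$, and is constant only for cones with vertex~$x$. So blow-ups and blow-downs converge, along subsequences, to minimizing cones. Moreover, the points at which no tangent cone is invariant under a subspace of dimension~$l$ form a set of Hausdorff dimension at most~$l-1$.

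We also use two deeper results.

\begin{theorem}\label{th:classical}
\leavevmode
\begin{enumerate}
\item If~$n\le3$, every classical minimizing cone is a model.
\item For every~$n$ there exists~$\delta_*>0$ such that every classical minimizing cone with vertex at the origin and~$\beta(0,1)\le\delta_*$ is a model.
\end{enumerate}
\end{theorem}

Part~(i) is Taylor's classification~\cite{Tay76}; see~\cite{LM17} for the setting of partitions.

Part~(ii), needed only for~$n\ge4$, is a consequence of the regularity theorems of~\cite{All72}, \cite{Sim93} and~\cite{CES22}, for order~$1$, $2$ and~$3$ respectively. These state that the interfaces of a minimizer which is close enough to a model in a ball centered on the spine form, in a smaller ball, a $C^{1,\alpha}$-perturbation of the faces. Indeed, a sequence of minimizing cones with~$\beta(0,1)\to0$ subconverges to a model with the origin in its spine. Being cones, its elements eventually have flat faces. Their unit normals add up to zero along each edge, so they are models.

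\begin{lemma}\label{lem:bernstein}
A classical minimizer~$\E$ which has a model as a blow-down is itself a model.
\end{lemma}

\begin{proof}
Let~$a$ be the blow-down, with order~$m$ and~$\sum_ia_i=0$. If~$m=0$, the claim follows from the density estimates, so let~$m\ge1$. After a dilation, $\E$ is $\frac1{10}$-close to~$a$ in~$B_2$. Let~$\Delta$ be the simplex with vertices~$\nabla a_i$, and let~$y$ be a point of the spine with~$|y|<1$.

By~\eqref{eq:gram}, on the facet of~$y+\Delta$ opposite to the $i$-th vertex we have~$a_i\le-\frac18$, while~$\max_la_l\ge0$. So~$E_i$ does not meet this facet. By the Knaster-Kuratowski-Mazurkiewicz Lemma, some point~$x\in y+\Delta$ belongs to all the~$m+1$ chambers.

For almost every~$y$, each point of~$y+\Delta$ has a tangent cone congruent to~$\mathcal C\times\R^{n-m}$, with~$\mathcal C$ a minimizing cone in~$\R^m$. At the point~$x$, this cone has~$m+1$ chambers, by the density estimates. By Theorem~\ref{th:classical}(i), it is a model of order~$m$. Thus~$r^{1-n}P(\E,B_r(x))$ has the same limit as~$r\to0$ and as~$r\to+\infty$. So~$\E$ is a cone with vertex~$x$, and hence a translate of its blow-down.
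\end{proof}

\subsection{Proofs of Theorems~\ref{th:main} and~\ref{th:eps}}

\begin{prop}\label{prop:reif}
For every~$\delta>0$ there exists~$r_1\in(0,\frac12)$ with the following property. Let~$s\ge1-r_1$, and let~$\E$ be $1$-minimal in~$B_1$. If~$n\ge4$, suppose also that~$\beta(0,1)\le r_1$.

Then~$\beta(x,r)\le\delta$ for all~$x\in B_{1/2}$ and~$r\le r_1$.
\end{prop}

\begin{proof}
We may assume that~$\delta\le\delta_*$. If the statement fails, there are $1$-minimal partitions~$\E^k$, with~$s_k\to1$, points~$x_k\in B_{1/2}$ and radii~$r_k\to0$ such that~$\beta_k(x_k,r_k)>\delta$.

If~$n\ge4$, we also have~$\beta_k(0,1)\to0$. In this case we enlarge~$r_k$, keeping~$\beta_k(x_k,r_k)>\delta$, until~$\beta_k(x_k,r)\le\delta$ for all~$r\in[2r_k,\frac12]$. We still have~$r_k\to0$, because~$\beta_k(x_k,r)\le\beta_k(0,1)/r$ for~$r\le\frac12$.

By Proposition~\ref{prop:limit}, a subsequence of~$(\E^k-x_k)/r_k$ converges to a classical minimizer~$\E$. A blow-down of~$\E$ is a model. For~$n\le3$ this is Theorem~\ref{th:classical}(i). For~$n\ge4$ it follows from Theorem~\ref{th:classical}(ii), since by lower semicontinuity~$\E$ satisfies~$\beta(0,R)\le\delta$ for all~$R\ge2$.

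By Lemma~\ref{lem:bernstein}, $\E$ is a model. The Hausdorff convergence of the chambers now gives~$\beta_k(x_k,r_k)\to0$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorems~\ref{th:main} and~\ref{th:eps}]
We apply Proposition~\ref{prop:reif} with~$\delta=\delta_0$, and Theorem~\ref{th:decay} to~$\E/r_1$. This gives
\begin{equation}\label{eq:final}
\beta(x,r)\le C(r/r_1)^{1/2}\qquad\text{for all }x\in B_{r_1/2}\text{ and }r\le r_1/2.
\end{equation}
Choose~$\rho\le r_1$ with~$C(\rho/r_1)^{1/2}\le\eta_0$. Proposition~\ref{prop:chart}, applied to~$\E/\rho$, provides the chart.
\end{proof}

\section{Convergence of the junctions and proofs of Theorems~\ref{th:entire} and~\ref{th:conv}}\label{sec:conv}

\begin{proof}[Proof of Theorem~\ref{th:conv}]
It is enough to construct the maps along a subsequence of any given subsequence. By Theorem~\ref{th:main} and scaling, we can cover~$\overline{\Omega'}$ by finitely many balls~$D_1,\dots,D_L$ such that, for large~$k$, $\E^k$ has charts~$(a^{k,l},\Phi^k_l)$ with uniform bounds in the concentric balls~$3D_l$.

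We pass to a subsequence, discard the cells which go to infinity, and compose with rigid motions tending to the identity. Then~$a^{k,l}=a^l$ does not depend on~$k$, and~$\Phi^k_l\to\Phi_l$ locally in~$C^1$, together with the inverses. The pair~$(a^l,\Phi_l)$ is a chart for~$\E$ in~$3D_l$.

Let~$\zeta_l$ be a smooth cut-off function, equal to~$1$ in~$D_l$ and supported in~$2D_l$. We set~$\Psi_{k,0}:=\id$ and
$$\Psi_{k,l}:=(\Phi^k_l)^{-1}\circ\Big(\zeta_l\,\Phi_l+(1-\zeta_l)\,\Phi^k_l\circ\Psi_{k,l-1}\Big).$$
Outside~$2D_l$, this map equals~$\Psi_{k,l-1}$. By induction on~$l$, the maps~$\Psi_{k,l}$ are of class~$C^{1,1/2}$ and tend to the identity in~$C^1(\R^n)$. So they are diffeomorphisms for large~$k$. Since the cells of a model are convex, the same induction shows that~$\Psi_{k,l}$ sends~$E_i\cap(D_1\cup\dots\cup D_l)$ into~$E^k_i$, for every~$i$.

Let~$\Psi_k:=\Psi_{k,L}$. Suppose that~$x\in\Omega'$ and~$\Psi_k(x)\in E^k_i$. Then~$\Psi_k(x)$ is a limit of points which belong only to~$E^k_i$. Their preimages must be in~$E_i$, so~$x\in E_i$.
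\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:entire}]
Let~$\E$ be $0$-minimal in~$\R^3$. Applying~\eqref{eq:final} to~$\E/R$ and letting~$R\to+\infty$, we find that~$\beta(0,r)=0$ for all~$r$. By the compactness of models, $\E$ is a model.

Conversely, let~$\mathcal A$ be a model with the origin in its spine. It is a classical minimizer, see~\cite{LM94}. Let~$\E^s$ minimize
$$\Ps_s(\E,B_2)+|\E\Delta\mathcal A|$$
among the partitions equal to~$\mathcal A$ outside~$B_1$. It exists by the direct method, and is $1$-minimal in~$B_1$. With the notation of Appendix~\ref{app:A}, comparison with~$\mathcal A$ gives
$$J_s(\E^s,B_2)+|\E^s\Delta\mathcal A|\le J_s(\mathcal A,B_2)+C(1-s).$$
By~\eqref{eq:gamma} and the minimality of~$\mathcal A$, we deduce that~$\E^s\to\mathcal A$ as~$s\to1$.

Fix~$s$ close to~$1$. By Theorems~\ref{th:main} and~\ref{th:conv}, there is a point~$x$ at which the rescalings~$\E_r:=(\E^s-x)/r$ converge, as~$r\to0$, to a model~$\mathcal A'$ congruent to~$\mathcal A$. Let~$\F$ agree with~$\mathcal A'$ outside a ball~$B$, and let~$\F_r$ be equal to~$\F$ in~$B$ and to~$\E_r$ outside. For small~$r$,
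$$\Ps_s(\E_r,B)\le\Ps_s(\F_r,B)+r^s|B|.$$
We use Fatou's Lemma on the left and dominated convergence on the right, and get~$\Ps_s(\mathcal A',B)\le\Ps_s(\F,B)$. Hence~$\mathcal A'$ and~$\mathcal A$ are $0$-minimal. Up to congruence and relabeling there are at most four models, so the same~$s_0$ works for all of them.
\end{proof}

\section{Fractional isoperimetric clusters and proof of Theorem~\ref{th:clusters}}\label{sec:clusters}

We use the following variational facts from~\cite[Section~3]{CM17}, which hold for each fixed~$s$.
\begin{enumerate}
\item An isoperimetric cluster is almost minimal in a neighborhood of every point.
\item The blow-ups at any point of an isoperimetric cluster, or of a $0$-minimal cone, converge along subsequences to $0$-minimal cones.
\item A tangent cone to a $0$-minimal cone, at a point other than the vertex, is invariant in the direction of that point. If~$\mathcal C\times\R$ is $0$-minimal, then so is~$\mathcal C$.
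\end{enumerate}

\begin{proof}[Proof of Theorem~\ref{th:clusters}]
Let~$\Sigma(\E)$ be the closed set of points which have no neighborhood where~$\E$ obeys Plateau's laws. If~$n\le3$, it is empty by~(i) and Theorem~\ref{th:main}.

For~$n\ge4$ we use Federer's reduction, as in~\cite[Section~4]{DVV24}. Suppose that blow-ups~$\E^k$ converge to~$\mathcal C$, and let~$x\notin\Sigma(\mathcal C)$. In a small ball centered at~$x$, the partition~$\mathcal C$ is as flat as we wish, and so is~$\E^k$ for large~$k$. By Theorem~\ref{th:eps}, a fixed neighborhood of~$x$ eventually misses~$\Sigma(\E^k)$. Therefore
\begin{equation}\label{eq:usc}
\limsup_{k\to+\infty}\HH^d_\infty\big(\Sigma(\E^k)\cap\overline{B_1}\big)\le\HH^d_\infty\big(\Sigma(\mathcal C)\cap\overline{B_1}\big).
\end{equation}

Assume that~$\HH^d(\Sigma(\E))>0$ for some~$d>n-4$. At $\HH^d$-almost every point of~$\Sigma(\E)$, the upper density of this set with respect to~$\HH^d_\infty$ is positive. Blowing up at such a point and using~\eqref{eq:usc}, we find a $0$-minimal cone whose set~$\Sigma$ has positive $\HH^d$-measure.

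If this cone is invariant under a subspace of dimension~$l\le n-4$, we repeat the argument at a point outside the subspace, which is $\HH^d$-null. By~(iii), the new cone is invariant under a subspace of dimension~$l+1$. We end with a cone~$\mathcal C\times\R^{n-3}$ with nonempty~$\Sigma$, where~$\mathcal C$ is $0$-minimal in~$\R^3$. This contradicts Theorem~\ref{th:entire}.
\end{proof}

\appendix

\section{Proofs of Lemma~\ref{lem:density} and Proposition~\ref{prop:limit}}\label{app:A}

The arguments follow~\cite{CRS10,CM17,DVV24} and~\cite{ADPM11,CN20} respectively.

\begin{proof}[Proof of Lemma~\ref{lem:density}]
We may assume that~$x=0$, $r=1$ and~$\Lambda\le1$. For~$t<1$, let~$A:=E_i\cap B_t$ and~$\mu(t):=|A|>0$. Transferring~$A$ to the $j$-th chamber gives
$$(1-s)\LL(A,E_j)\le(1-s)\LL(A,E_i\setminus A)+|A|\le(1-s)\LL(A,B_t^c)+|A|.$$
We sum over~$j\ne i$, and use the isoperimetric inequality~$(1-s)\LL(A,A^c)\ge c|A|^{1-s/n}$, in which~$c$ is dimensional (see~\cite{FS08}). For~$t$ below a constant, the volume term is absorbed, and
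$$\mu(t)^{1-s/n}\le C(1-s)\LL(A,B_t^c)\le C(1-s)\int_0^t\frac{\mu'(\rho)}{(t-\rho)^s}\,d\rho.$$
Let~$F(t):=\int_0^t\mu^{1-s/n}$. Integrating, we get
$$F(t)\le Ct^{1-s}\mu(t)=Ct^{1-s}F'(t)^{n/(n-s)}.$$
Thus~$(F^{s/n})'\ge ct^{-(1-s)(n-s)/n}$. Hence~$F(t)\ge ct^{n+1-s}$, and so~$\mu(t)\ge ct^n$.
\end{proof}

For a ball~$B$, we set
$$J_s(\E,B):=\frac12\iint_{B\times B}\one_{\{u(x)\ne u(z)\}}K(x-z)\,dx\,dz.$$
Let~$s_k\to1$. By~\cite[Theorems~1 and~2]{ADPM11} and~\cite{Dav02}, applied to each chamber, a sequence with~$J_{s_k}(\E^k,B)$ bounded is precompact in~$L^1_{\rm loc}(B)$. Moreover,
\begin{equation}\label{eq:gamma}
\liminf_{k\to+\infty}J_{s_k}(\E^k,B)\ge\omega_{n-1}P(\E,B)\qquad\text{and}\qquad
\lim_{k\to+\infty}J_{s_k}(\F,B)=\omega_{n-1}P(\F,B),
\end{equation}
whenever~$\E^k\to\E$ and the chambers of~$\F$ have finite perimeter in~$B$.

\begin{proof}[Proof of Proposition~\ref{prop:limit}]
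Filling~$B_R$ with a single chamber, we see that~$\Ps_{s_k}(\E^k,B_R)\le C_R$. So a subsequence converges to a partition~$\E$ of locally finite perimeter.

Let~$\F$ have locally finite perimeter and agree with~$\E$ outside~$B_R$. Let~$Z_k$ be the set where~$\E^k$ and~$\F$ differ. For~$\rho\in(R+1,R+2)$, we compare~$\E^k$ with the partition equal to~$\F$ in~$B_\rho$ and to~$\E^k$ outside. This gives
$$J_{s_k}(\E^k,B_\rho)\le J_{s_k}(\F,B_\rho)+e_k(\rho)+\Lambda_k|B_\rho|,\qquad
e_k(\rho):=C(1-s_k)\int_{Z_k\cap B_\rho}\frac{dx}{(\rho-|x|)^{s_k}}.$$
By Fubini's Theorem,
$$\int_{R+1}^{R+2}e_k(\rho)\,d\rho\le C(1-s_k)|B_R|+C\,|Z_k\cap(B_{R+2}\setminus B_R)|\to0.$$
So~$e_k(\rho)\to0$ for some~$\rho$, along a subsequence. By~\eqref{eq:gamma}, $P(\E,B_\rho)\le P(\F,B_\rho)$.
\end{proof}

\section{Proof of Proposition~\ref{prop:chart}}\label{app:B}

Let~$b^{x,r}$ be a model to which~$\E$ is $2\eta r^{3/2}$-close in~$B_r(x)$. Let~$a:=b^{0,1/2}$, and relabel so that its index set is~$I=\{1,\dots,m+1\}$.

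For~$z\in M_{ij}\cap B_{1/4}$, Lemma~\ref{lem:compare} shows that~$\nabla b^{z,r}_{ij}$ converges as~$r\to0$ to a unit vector~$\nu_{ij}(z)$, with an error at most~$C\eta r^{1/2}$. We set~$P^z_{ij}(x):=\nu_{ij}(z)\cdot(x-z)$. By the same lemma, $|P^z_{ij}-a_{ij}|\le C\eta$ in~$B_1$. Also, if~$x\in B_{1/8}$, $r\le\frac18$ and~$|z-x|\le r$,
\begin{equation}\label{eq:jets}
|P^z_{ij}-b^{x,2r}_{ij}|\le C\eta r^{3/2}\qquad\text{in }B_{2r}(x).
\end{equation}

Let~$\rho_l:=1000^{-l}$. By induction on~$l$, we construct functions~$\phi_l$ with~$\|\phi_l-a_l\|_{C^{1,1/2}(\R^n)}\le C\eta$ and
\begin{equation}\label{eq:taylor}
T_z(\phi_i-\phi_j)=P^z_{ij}\qquad\text{for all }i,j\le l\text{ and }z\in M_{ij}\cap\overline{B_{\rho_l}},
\end{equation}
where~$T_z$ denotes the first order Taylor polynomial at~$z$.

We start from~$\phi_1:=a_1$. Given~$\phi_1,\dots,\phi_{l-1}$, we prescribe at each~$z\in M_{li}\cap\overline{B_{\rho_l}}$, with~$i<l$, the polynomial
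$$Q^{z,i}:=T_z\phi_i+P^z_{li}.$$
Let~$(z,i)$ and~$(z',j)$ be two such pairs, and let~$r>0$ satisfy~$|z-z'|\le r\le2\rho_l$. We claim that
\begin{equation}\label{eq:whitney}
|Q^{z,i}-Q^{z',j}|\le C\eta r^{3/2}\qquad\text{in }B_r(z).
\end{equation}
For~$i=j$ this follows from~\eqref{eq:jets}. For~$i\ne j$, let~$b:=b^{z,160r}$. If~$\eta_0$ is small, both~$b_i(z)$ and~$b_j(z)$ are within~$2r$ of the largest component of~$b(z)$. By Lemma~\ref{lem:find}, there is a point of~$M_{ij}$ in~$B_{80r}(z)\subseteq B_{\rho_{l-1}}$. So~\eqref{eq:jets} and~\eqref{eq:taylor} give~$\phi_i-\phi_j=b_{ij}+O(\eta r^{3/2})$ in~$B_r(z)$. Using~\eqref{eq:jets} again,
$$Q^{z,i}-Q^{z',j}=b_{ij}+b_{li}-b_{lj}+O(\eta r^{3/2})=O(\eta r^{3/2}),$$
which is~\eqref{eq:whitney}.

Taking~$z=z'$ and~$r\to0$, we see that~$Q^{z,i}$ does not depend on~$i$. The values and gradients of~$Q^{z,i}-a_l$ at~$z$ are bounded by~$C\eta$. Whitney's Extension Theorem~\cite[Chapter~VI]{Ste70}, applied to these polynomials, gives~$\phi_l-a_l$. If there are no such points~$z$, we take~$\phi_l:=a_l$.

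Now let~$c:=\rho_4/2$, $x\in E_i\cap B_c$ and~$j\in I\setminus\{i\}$. If~$x\in E_j$, then~$\phi_i(x)=\phi_j(x)$. If~$x\notin E_j$, we claim that~$\phi_i(x)>\phi_j(x)$. To see this, let~$r:=\min\{\dist(x,M_{ij}),c\}>0$. Put~$b:=b^{x,2r}$ if~$r<c$, and~$b:=a$ if~$r=c$. In both cases~$\E$ is $C\eta r$-close to~$b$ in~$B_r(x)$, and
$$|(\phi_i-\phi_j)(x)-b_{ij}(x)|\le C\eta r.$$
Since~$B_r(x)$ does not meet~$M_{ij}$, Lemma~\ref{lem:find} forces~$b_j(x)<\max_lb_l(x)-\frac r{40}$. So~$b_{ij}(x)\ge\frac r{40}-C\eta r$, and the claim holds for small~$\eta_0$.

As the chambers cover~$B_c$, we conclude that~$E_i=\{\phi_i=\max_l\phi_l\}$ in~$B_c$. Finally, we subtract the same affine function from all the~$a_i$ and~$\phi_i$ so that~$\sum_ia_i=0$, and define
$$\Phi(x):=x+2\sum_{i\in I}(\phi_i-a_i)(x)\,\nabla a_i.$$
Then~$\|\Phi-\id\|_{C^{1,1/2}(\R^n)}\le C\eta\le\frac12$, so~$\Phi$ is a diffeomorphism. By~\eqref{eq:gram}, $a_{ij}\circ\Phi=\phi_i-\phi_j$. By~\eqref{eq:taylor}, the gradient of this function has unit length on~$M_{ij}\cap B_c$. Thus~$(a,\Phi)$ is a Plateau chart in~$B_c$.\qed

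\end{document}
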